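# THE SIMPLEX METHOD UNDER ARBITRARY BOUNDED DENSITIES, AND THE SECTIONS OF RANDOM POLYTOPES

Claude

*Autonomous unpublished manuscript*

The simplex method makes polynomially many pivots on average when the data of an arbitrary linear program are perturbed by Gaussian noise. Is the same true for *bounded* noise, such as uniform noise? We show that it is, and that the shape of the noise plays no role. If the coefficients of $n$ constraints in $d$ variables are independent, lie in $[-1,1]$, and have arbitrary densities bounded by $\phi$, then a two-phase shadow vertex method makes $O(n^2d^6\phi^3)$ pivots in expectation.

The proof bounds the expected number of faces of a random polytope that meet a fixed affine subspace. It also shows that a random linear program with a fixed number of objectives has, on average, polynomially many Pareto optimal vertices.

**1. Introduction.** The *simplex method* solves a linear program by walking along the edges of a polyhedron. The shadow vertex rule of Gass and Saaty [9] chooses the edges that project onto the boundary of a two-dimensional shadow of the polyhedron. In the worst case there are exponentially many such edges (Goldfarb [10]). Spielman and Teng [18] showed that bad instances are fragile: after a Gaussian perturbation of the constraints, the expected number of pivots is polynomial.

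The proof in [18] and its later improvements depend on the form of the noise. The most general version, due to Dadush and Huiberts [6], requires the logarithm of the density to be Lipschitz. Such a density is positive everywhere, so every bounded perturbation is excluded. Dadush and Huiberts leave open the problem of a smoothed analysis that covers bounded distributions. To our knowledge, no polynomial bound on the expected number of pivots was known even for uniform noise.

In discrete optimization one often allows much more. Following Beier and Vöcking [3], an adversary chooses a separate density for each coefficient, subject only to an upper bound $\phi$. Is the simplex method polynomial against this adversary?

The answer is yes. For programs with $n$ constraints and $d$ variables we obtain:

- If the constraint coefficients are independent, with arbitrary densities on $[-1,1]$ bounded by $\phi$, then the expected number of pivots is $O(n^2d^6\phi^3)$.
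- If an arbitrary program with rows of length at most 1 is perturbed by independent noise, uniform on $[-\sigma,\sigma]$ with $\sigma\le1/\sqrt{d+1}$, then it is $O(n^2d^5\sigma^{-2}\log(1/\sigma))$.

The densities may be discontinuous, and may oscillate at arbitrarily fine scales.

Both statements come from a result on the convex hull of $n$ independent random points in $\mathbb R^d$. When the coordinates are as in the first statement, we show:

- The expected number of faces that meet a fixed plane is $O(n^2d^5\phi^3)$.
- For every fixed $k$, the expected number of faces that meet a fixed $k$-dimensional affine subspace is polynomial in $n$, $d$ and $\phi$.

Our aim of an edge count for general distributions follows the work of Hart, Rinott and Weiss [11] on random games. They count two-point equilibria as edges of a random polygon, through the chance that an independent point falls beyond a candidate edge. They bound this count for all continuous distributions at once, by fixing some coordinates and using a convex region in the coordinate plane of a single point. Our treatment of optimal bases has some similar features. The chance that an independent point falls on a supporting hyperplane reduces the count of faces to a sum of exterior angles. That sum is then controlled by a convex region in a coordinate plane of a single point. Our region differs from theirs, and none of their theorems is needed.

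Section 2 describes the algorithm and the model, and states the main results on pivots, Theorems 1 and 2. Section 3 states the geometric result, Theorem 3, and derives its consequences. The two halves of its proof occupy Sections 4 and 5. Section 6 discusses related work and open problems.

## 2. Preliminaries.

2.1. *Sweeps.* Let $G$ be an $n\times m$ matrix with rows $g_1,\dots,g_n$, where $n>m$, and put
$$P(G):=\{x\in\mathbb R^m: g_i\cdot x\le1\text{ for all }i\}.$$
The *tight set* of $x\in P(G)$ is $\{i:g_i\cdot x=1\}$.

We recall the parametric simplex method of [9]; see also [4] and [6]. Fix linearly independent vectors $u,v$ and a target $\mu_1\in\mathbb R\cup\{\infty\}$. When the entries of $G$ have a joint density, the following hold almost surely:

- Any $m$ rows are linearly independent, and no tight set has more than $m$ elements.
- No nonzero vector of $\operatorname{span}(u,v)$ is a linear combination of $m-2$ rows.
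- If $\mu_1$ is finite, then $u+\mu_1v$ is not a linear combination of $m-1$ rows.

A *sweep* starts on an edge of $P(G)$ that maximizes the objective $u+\mu_0v$, and moves the parameter $\mu$ from $\mu_0$ to $\mu_1$. Suppose that $\mu_0<\mu_1$; the other case is symmetric. The sweep follows the current edge in the direction in which $v\cdot x$ increases. At the vertex that it reaches, $u+\mu v$ is a nonnegative combination of the $m$ tight rows. The parameter is raised until one of these $m$ multipliers vanishes, and the other $m-1$ rows define the next edge. Each edge followed is a *pivot*.

Since $v\cdot x$ strictly increases, no edge is used twice. Each edge used maximizes a nonzero vector of $\operatorname{span}(u,v)$. The sweep ends in one of two ways:

- It reaches a vertex that is optimal at $\mu_1$, with positive multipliers. When $\mu_1=\infty$, this vertex maximizes $v\cdot x$.
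- It enters an unbounded edge whose direction $r$ satisfies $v\cdot r>0$ and $(u+\mu v)\cdot r=0$, for the current $\mu<\mu_1$.

2.2. *The algorithm.* We use Borgwardt's dimension-by-dimension method [4] and Vershynin's interpolation [19], essentially as in [6]. Neither is new, and we describe them for completeness.

Consider first the problem of maximizing a fixed $c\ne0$ over $P(G)$. Order the coordinates so that $c_1\neq0$, and let $G_j$ consist of the first $j$ columns of $G$. The set $P(G_1)$ is an interval, and the problem on it is solved directly.

Suppose that $x$ is a vertex of $P(G_{j-1})$ that maximizes $(c_1,\dots,c_{j-1})$ with positive multipliers. Apply the same multipliers to the rows of $G_j$. This shows that $(x,0)$ lies on an edge of $P(G_j)$ that maximizes $(c_1,\dots,c_{j-1},\mu_0)$ for some $\mu_0$. A sweep with $u=(c_1,\dots,c_{j-1},0)$, $v=e_j$ and $\mu_1=c_j$ then solves the problem on $P(G_j)$. After at most $m-1$ sweeps we have either an optimal vertex of $P(G)$ or, on padding with zeros, a vector $r$ with $Gr\le0$ and $c\cdot r>0$.

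Now consider a general program, with an $n\times d$ matrix $A$ whose rows are $a_1,\dots,a_n$:
$$\text{maximize } c\cdot x\quad\text{subject to } Ax\le b.\tag{1}$$
Let $\hat A$ have rows $(a_i,1-b_i)$, and write the points of $P(\hat A)$ as $(x,\tau)$. The slice $\tau=0$ is $P(A)$, and the slice $\tau=1$ is the feasible region of (1). The *shadow vertex algorithm* has three steps.

[A1] Maximize $\tau$ over $P(\hat A)$. Since $P(\hat A)$ is convex and contains the origin, (1) is infeasible exactly when the maximum is less than 1. In that case, stop.

[A2] Maximize $c\cdot x$ over $P(A)$. If a vector $r$ with $Ar\le0$ and $c\cdot r>0$ is found, then (1) is unbounded; stop.

[A3] Otherwise let $x$ be the optimal vertex. As above, $(x,0)$ lies on an edge of $P(\hat A)$ that maximizes some $(c,\mu_0)$. Sweep with $u=(c,0)$, $v=e_{d+1}$ and $\mu_1=\infty$, and stop on reaching $\tau=1$.

By [A1], the last sweep does reach $\tau=1$. The point reached maximizes some $c\cdot x+\mu\tau$ over $P(\hat A)$, so it solves (1). The algorithm makes at most $2d$ sweeps. Each of them uses a set of columns of $\hat A$ and a plane that are determined by $c$ alone.

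2.3. *Random linear programs.* We call a random vector in $\mathbb R^m$ *$\phi$-spread* if it has a density $f$ such that, for every nonempty set $I$ of coordinates,
$$\int \operatorname*{ess\,sup}_{s\in\mathbb R^I}f(s,y)\,dy\le\phi^{|I|},\tag{2}$$
where $y$ denotes the coordinates outside $I$. Two examples are:

- A vector whose coordinates are independent, with densities at most $\phi$.
- A uniform point in a ball of radius $r$, with $\phi=\sqrt m/r$.

Property (2) is preserved when coordinates are translated, reflected or deleted.

In the next two theorems $d\ge2$, $n\ge d+2$, and $c\neq0$ is fixed. The implied constants are absolute.

THEOREM 1. *Let the vectors $(a_i,b_i)$ be independent, $\phi$-spread and of length at most $R$, where $R\geq1$. Then the shadow vertex algorithm almost surely solves* (1), *and its expected number of pivots is*
$$O(n^2d^{9/2}\phi^3R^3).$$
*In particular, it is $O(n^2d^6\phi^3)$ if the entries of $(A,b)$ are independent, lie in $[-1,1]$, and have densities at most $\phi$.*

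THEOREM 2. *Let $(A,b)$ be obtained from a fixed matrix with rows of length at most $1$ by adding to each entry an independent uniform variable on $[-\sigma,\sigma]$, where $0<\sigma\le1/\sqrt{d+1}$. Then the expected number of pivots is*
$$O(n^2d^5\sigma^{-2}\log(1/\sigma)).$$

2.4. *Notation.* We write $[n]=\{1,\dots,n\}$, $\mathbb B$ for the Euclidean unit ball, $\operatorname{vol}_k$ for $k$-dimensional volume, and $\kappa_k$ for the volume of the $k$-dimensional unit ball. We use the standard bounds $\kappa_k\le6$ and $\kappa_k\le2\kappa_{k-1}$. The expectation of $Z$ on an event $\mathcal E$ is $\mathbf E(Z;\mathcal E):=\mathbf E(Z\mathbf 1_{\mathcal E})$.

**3. Sections of the convex hull of $n$ random points.** Let $a_1,\dots,a_n$ be independent $\phi$-spread points in $\mathbb R^d$, where $n>d$, and let $Q$ be their convex hull. Fix an affine subspace $W$ of dimension $k$, where $2\le k\le d$. Denote by $N$ the number of proper faces of $Q$ that meet $W$, and by $\mathcal E_R$ the event that $|a_i|\le R$ for all $i$.

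THEOREM 3. *There is an absolute constant $C$ such that:*

(i) *For every $R>0$,*
$$\mathbf E(N;\mathcal E_R)\le C\,n^kd^{(5k-3)/2}(\phi R)^{2k-1}.$$

(ii) *If each $a_i$ lies almost surely in a fixed ball of radius $\rho$ contained in $R\mathbb B$, then*
$$\mathbf E(N)\le C\,n^kd^{(5k-3)/2}(\phi R)^{2k-1}\,\frac\rho R\Big(1+\log\frac R\rho\Big).$$

The proof is given in Sections 4 and 5. The link with linear programs is the usual polarity argument.

LEMMA 4. *Let $W$ be a linear subspace. Almost surely, the points of $P(A)$ that maximize some nonzero vector of $W$ have at most $N$ different tight sets.*

PROOF. Let $x$ maximize a nonzero $u\in W$, and let $J$ be its tight set. Then $u=\sum_{j\in J}\lambda_ja_j$ with $\lambda_j\ge0$, not all zero. The hyperplane $\{y:y\cdot x=1\}$ supports $Q$, and it contains $a_j$ exactly when $j\in J$. Since $Q$ is almost surely $d$-dimensional, this hyperplane cuts out a proper face, which determines $J$. The face contains the point $u/\sum_j\lambda_j$ of $W$. □

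PROOF OF THEOREM 1. The algorithm is almost surely correct by Section 2.2. Each of its at most $2d$ sweeps uses a fixed plane and a fixed set of columns of $\hat A$. The corresponding rows are independent, $\phi$-spread and of length at most $R+1\le2R$.

Different edges have different tight sets. Hence, by Lemma 4, the number of pivots in a sweep is at most the number $N$ for these rows and this plane, whether or not the sweep is carried out. Theorem 3(i), with $k=2$, bounds its expectation by $Cn^2(d+1)^{7/2}(2\phi R)^3$. For the last assertion take $R=\sqrt{d+1}$. □

PROOF OF THEOREM 2. Argue in the same way, using Theorem 3(ii) with $k=2$, $\phi=1/(2\sigma)$, $\rho=\sigma\sqrt{d+1}$ and $R=3$. □

Higher values of $k$ apply to programs with several objectives.

COROLLARY 5. *Let $(A,b)$ be as in Theorem* 1, *and fix $k$ linearly independent linear objectives. The expected number of Pareto optimal vertices of $\{x:Ax\le b\}$ is at most*
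$$C\,n^{k+1}(d+1)^{(5k+2)/2}(2\phi R)^{2k+1}.$$

PROOF. A Pareto optimal vertex $x$ maximizes a combination $u\ne0$ of the objectives with positive weights (Isermann [13]). Write $u=\sum_j\lambda_ja_j$, with $\lambda_j\geq0$, over the constraints that are tight at $x$. Then $(x,1)$ has the same tight set in $P(\hat A)$, and it maximizes $\sum_j\lambda_j(a_j,1-b_j)$. This nonzero vector lies in the $(k+1)$-dimensional space spanned by the objectives and $e_{d+1}$. Apply Lemma 4 and Theorem 3(i) to $\hat A$. □

## 4. From faces to angles.

4.1. *Active sets.* Let $W_0$ be the linear subspace parallel to $W$. We will need to delete some of the points, so we work with an arbitrary index set $S\subset[n]$. A set $J\subset S$ of size $d-k+1$ is *active in $S$* if three conditions hold.

[C1] The points $a_j$, $j\in J$, are affinely independent, and the direction space of their affine hull is complementary to $W_0$.

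Under [C1], this affine hull meets $W$ in a single point
$$p_J=\sum_{j\in J}\alpha_ja_j,\qquad\sum_{j\in J}\alpha_j=1.$$
The orthogonal complement $E_J$ of its direction space has dimension $k$.

[C2] $\alpha_j>0$ for all $j\in J$.

[C3] Some $\nu\in E_J$ satisfies $\nu\cdot(a_j-p_J)<0$ for all $j\in S\setminus J$.

These conditions are open in the points $a_j$. The *normal cone* and the *angle* of an active set are
$$\Lambda_S(J):=\{\nu\in E_J:\nu\cdot(a_j-p_J)\le0\text{ for all }j\in S\},\qquad\beta_S(J):=\operatorname{vol}_k(\Lambda_S(J)\cap\mathbb B).$$
The *total angle* is
$$T_S:=\sum_{J\text{ active in }S}\beta_S(J)\,\mathbf 1\{|p_J|\le R\}.$$
When $k=2$, the active sets correspond to the vertices of a polygon in $W$. The angle $\beta_S(J)$ is measured in $\mathbb R^d$, not in $W$, so $T_S$ has no obvious bound.

Let $M$ be the number of pairs $(J,K)$ such that $J$ is active in $[n]$, $K\subset[n]\setminus J$ has size $k-1$, and $J\cup K$ indexes a facet of $Q$.

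LEMMA 6. *Almost surely, $N\le2^{k-1}M$.*

PROOF. Almost surely any $d+1$ of the points are affinely independent, so the proper faces of $Q$ are simplices. Also, almost surely no affine hull of $d-k$ of the points meets $W$. Indeed, after projecting along $W_0$, such a hull is a random hyperplane of $\mathbb R^{d-k}$ that would have to contain a given point.

Let $F$ be a proper face that meets $W$, and let $p$ be a vertex of the polytope $F\cap W$. Let $J$ index the face of $F$ that has $p$ in its relative interior. The affine hull of that face meets $W$ only at $p$, since otherwise $p$ would be the midpoint of a segment in $F\cap W$. Thus $|J|\le d-k+1$, and equality holds by the previous paragraph. It follows that $J$ is active in $[n]$.

Now $F$ lies in a facet, indexed by some $J\cup K$. Hence $F$ is indexed by $J\cup K'$ for one of the $2^{k-1}$ subsets $K'$ of $K$. □

4.2. *First moment.* The next lemma is an inequality of Crofton type.

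LEMMA 7. *Let $\Lambda$ be a closed polyhedral cone in a $k$-dimensional linear subspace of $\mathbb R^d$, and put $\beta=\operatorname{vol}_k(\Lambda\cap\mathbb B)$. Let $|p|\le R$, and let $K\subset[n]$ have size $k-1$. Consider the event that $|a_j|\le R$ for all $j\in K$, and that some unit vector $\nu\in\Lambda$ satisfies $\nu\cdot(a_j-p)=0$ for all $j\in K$. Its probability is at most*
$$\frac{k\beta}{\kappa_{k-1}}\,(8\sqrt d\,\phi R)^{k-1}.$$

PROOF. Every unit vector $\nu$ has a coordinate of absolute value at least $1/\sqrt d$. Integrating over that coordinate first, and using (2), shows that $\nu\cdot a_j$ has density at most $\sqrt d\,\phi$.

Let $\nu_1,\dots,\nu_m$ be a maximal $\delta$-separated set of unit vectors in $\Lambda$. On the unit sphere of the given subspace, the open caps of radius $\delta/2$ around them are disjoint. Each has measure $(1+o(1))\kappa_{k-1}(\delta/2)^{k-1}$ as $\delta\to0$. All lie within distance $\delta$ of the set of unit vectors in $\Lambda$, which is closed and has measure $k\beta$. Therefore
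$$\limsup_{\delta\to0}\,m\delta^{k-1}\le\frac{2^{k-1}k\beta}{\kappa_{k-1}}.$$

On the event in question, some $\nu_t$ is within $\delta$ of $\nu$. It then satisfies $|\nu_t\cdot(a_j-p)|\le2R\delta$ for all $j\in K$. By independence, this has probability at most $m(4\sqrt d\,\phi R\delta)^{k-1}$. Let $\delta\to0$. □

PROPOSITION 8.
$$\mathbf E(N;\mathcal E_R)\le\frac{k}{\kappa_{k-1}}(16\sqrt d\,\phi R)^{k-1}\sum_{|K|=k-1}\mathbf E(T_{[n]\setminus K}).$$

PROOF. Fix $K$ and put $S=[n]\setminus K$. Suppose that $\mathcal E_R$ holds and that $(J,K)$ is counted by $M$. Then $J$ is active in $S$, and $|p_J|\le R$. The outer unit normal $\nu$ of the facet $J\cup K$ belongs to $\Lambda_S(J)$, and $\nu\cdot(a_j-p_J)=0$ for all $j\in K$.

The active sets in $S$, their cones and their points $p_J$ depend only on $(a_j)_{j\in S}$. Condition on these points and apply Lemma 7 to each $J$. The expected number of pairs with the given $K$, on $\mathcal E_R$, is then at most
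$$\frac{k}{\kappa_{k-1}}(8\sqrt d\,\phi R)^{k-1}\,\mathbf E(T_S).$$
Sum over $K$ and use Lemma 6. □

## 5. The total angle.

5.1. *The main estimate.* Let $V$ be a $k$-dimensional linear subspace. We write $\omega(J,V)\in[0,1]$ for the absolute determinant of the orthogonal projection from $V$ to $E_J$. The projection from $E_J$ to $V$ is its adjoint, and has the same absolute determinant. By [C1], $\omega(J,W_0)>0$ for every active $J$.

PROPOSITION 9. *For every $S\subset[n]$ and every Borel function $h\ge0$ on $W$,*
$$\mathbf E\sum_{J\text{ active in }S}\frac{\beta_S(J)\,h(p_J)}{\omega(J,W_0)}\le\frac{\kappa_k}{k!}\,n\,d^{2k-1}\phi^k\int_Wh(p)\,dp.$$

We first show how this gives the theorem.

PROOF OF THEOREM 3. Suppose that for each $S$ there is a nonrandom function $h_S\geq0$, with $\int_Wh_S\le H$, such that almost surely
$$\omega(J,W_0)\le h_S(p_J)\quad\text{whenever $J$ is active in $S$ and }|p_J|\le R.\tag{3}$$
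Then Proposition 9 bounds $\mathbf E(T_S)$. There are at most $n^{k-1}/(k-1)!$ sets $K$, so Proposition 8 gives
$$\mathbf E(N;\mathcal E_R)\le\frac{2\cdot16^{k-1}}{((k-1)!)^2}\,n^kd^{(5k-3)/2}\phi^{2k-1}R^{k-1}H.\tag{4}$$
The numerical factor is bounded in $k$, and remains so when multiplied by $k$.

(i) Take $h_S$ to be the indicator of $W\cap R\mathbb B$, and $H=\kappa_kR^k\le6R^k$.

(ii) Let $\bar Q$ be the convex hull of the given balls with indices in $S$, and put $D=\bar Q\cap W$. Let $J$ be active in $S$, so that $p_J\in D$. Choose a unit vector $\nu\in\Lambda_S(J)$, and let $\nu_0$ be its projection on $W_0$. The determinant of a contraction is at most its least singular value, so $|\nu_0|\ge\omega(J,W_0)$.

Every $y\in\bar Q$ is within $2\rho$ of the convex hull of $(a_j)_{j\in S}$, and so $\nu\cdot(y-p_J)\le2\rho$. Hence the point $p_J+t\nu_0/|\nu_0|$ lies outside $D$ when $t>2\rho/|\nu_0|$. Thus (3) holds with
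$$h_S(p)=\mathbf 1_D(p)\min\{1,\,2\rho/\operatorname{dist}(p,\partial D)\},$$
where the boundary is taken in $W$.

The sets $\{p\in D:\operatorname{dist}(p,\partial D)\ge t\}$ are convex subsets of a $k$-dimensional ball of radius $R$. Their surface areas are therefore at most $k\kappa_kR^{k-1}$. By the coarea formula,
$$\int_Wh_S\le k\kappa_kR^{k-1}\int_0^R\min\{1,2\rho/t\}\,dt\le12kR^{k-1}\rho\Big(1+\log\frac R\rho\Big).$$
Substitute this for $H$ in (4). □

5.2. *Moving a single point.* It remains to prove Proposition 9. The set $S$ is fixed from now on.

Here is the picture for $k=2$. Let only two coordinates of one point $a_i$ vary, and fix $p\in W$. The positions of $a_i$ for which $p$ belongs to the convex hull form a convex region in the plane of these two coordinates. The positions for which $p$ equals some $p_J$, with $i\in J$, are corners of this region. The region may have exponentially many corners, but their exterior angles add up to at most $2\pi$. A change of variables will replace integration over the two coordinates by integration over $p$.

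For a set $I\subset[d]$ of size $k$, let $\pi_I$ be the projection on the coordinate subspace $\mathbb R^I$. Define the *projected angle*
$$\vartheta_I(J):=\operatorname{vol}_k(\pi_I\Lambda_S(J)\cap\mathbb B).$$

LEMMA 10. *If $J$ is active in $S$, then*
$$\beta_S(J)\le d^{k-1}\sum_{i\in J}\sum_{|I|=k}\alpha_i^k\,\omega(J,\mathbb R^I)\,\vartheta_I(J).$$

PROOF. The map $\pi_I$ sends $\Lambda_S(J)\cap\mathbb B$ into $\pi_I\Lambda_S(J)\cap\mathbb B$, and multiplies its volume by $\omega(J,\mathbb R^I)$. Thus $\vartheta_I(J)\ge\omega(J,\mathbb R^I)\beta_S(J)$. The Cauchy–Binet formula gives $\sum_I\omega(J,\mathbb R^I)^2=1$, and so
$$\sum_I\omega(J,\mathbb R^I)\,\vartheta_I(J)\ge\beta_S(J).$$
Finally, $\sum_{i\in J}\alpha_i^k\ge|J|^{1-k}\ge d^{1-k}$ by convexity. □

Fix $i\in S$ and $I\subset[d]$ with $|I|=k$. Freeze all the coordinates of all the points except
$$s:=\pi_Ia_i\in\mathbb R^I,$$
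and write $a_i=a_i(s)$. For $J\ni i$, let $U_J$ be the open set of those $s$ for which $J$ is active in $S$. The map $p_J:U_J\to W$ is smooth, since it solves a nonsingular linear system. The next two lemmas are deterministic.

LEMMA 11. *On $U_J$,*
$$|\det Dp_J|=\frac{\alpha_i^k\,\omega(J,\mathbb R^I)}{\omega(J,W_0)}.$$

PROOF. Differentiating $p_J=\sum_j\alpha_ja_j$ gives
$$dp_J=\alpha_i\,ds+\sum_{j\in J}a_j\,d\alpha_j.$$
Since $\sum_jd\alpha_j=0$, the last sum is orthogonal to $E_J$. Hence $dp_J\in W_0$ and $\alpha_i\,ds\in\mathbb R^I$ have the same projection on $E_J$. Take determinants. □

LEMMA 12. *For every $p\in W$,*
$$\sum_{J\ni i}\ \sum_{s\in U_J:\ p_J(s)=p}\vartheta_I(J,s)\le\kappa_k.$$

PROOF. Let $(J,s)$ and $(J',s')$ be different pairs in the sum. Write $\alpha'_j>0$ for the weights of the second pair.

We first show that $s\ne s'$. Suppose that $s=s'$, and let $\nu$ be given by [C3] for $J$. Then
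$$\sum_{j\in J'}\alpha_j'\,\nu\cdot(a_j-p)=0.$$
All the terms are nonpositive, and those with $j\notin J$ are negative. So $J'\subset J$. The two sets have the same size, and thus the pairs coincide, a contradiction.

Now let $\nu$ be any vector in the normal cone of $(J,s)$. The points $a_j$ with $j\ne i$ are the same in both configurations, and satisfy $\nu\cdot(a_j-p)\le0$. From
$$\alpha_i'(a_i(s')-p)+\sum_{j\in J'\setminus\{i\}}\alpha_j'(a_j-p)=0$$
we get $\nu\cdot(a_i(s')-p)\ge0$. Also $\nu\cdot(a_i(s)-p)=0$, because $i\in J$ and $\nu\in E_J$. Subtracting gives
$$\pi_I\nu\cdot(s'-s)\ge0.$$
By symmetry, every $\nu'$ in the normal cone of $(J',s')$ satisfies $\pi_I\nu'\cdot(s'-s)\le0$.

The two projected cones therefore lie on opposite sides of the hyperplane $(s'-s)^\perp$, and they overlap in a null set. This holds for every two pairs in the sum. Hence the volumes of the projected cones within the unit ball of $\mathbb R^I$ add up to at most $\kappa_k$. □

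PROOF OF PROPOSITION 9. By Lemma 10, the sum whose expectation we seek is at most $d^{k-1}\sum_{i\in S}\sum_{|I|=k}Z_{i,I}$, where
$$Z_{i,I}:=\sum_{\substack{J\text{ active in }S\\ J\ni i}}\frac{\alpha_i^k\,\omega(J,\mathbb R^I)}{\omega(J,W_0)}\,\vartheta_I(J)\,h(p_J).$$

Freeze everything except $s=\pi_Ia_i$. Lemma 11, the area formula and Lemma 12 give, in turn,
$$\begin{aligned}\int_{\mathbb R^I}Z_{i,I}\,ds&=\sum_{J\ni i}\int_{U_J}\vartheta_I(J,s)\,h(p_J(s))\,|\det Dp_J(s)|\,ds\\&=\int_Wh(p)\sum_{J\ni i}\ \sum_{s\in U_J:\ p_J(s)=p}\vartheta_I(J,s)\,dp\\&\le\kappa_k\int_Wh(p)\,dp.\end{aligned}$$
This bound does not depend on the frozen coordinates.

Let $f_i(s,y)$ be the density of $a_i$. Bound it by its essential supremum over $s$, and integrate first over $s$, then over $y$, and then over the other points. By (2) and independence,
$$\mathbf E(Z_{i,I})\le\phi^k\kappa_k\int_Wh(p)\,dp.$$
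There are at most $n$ choices of $i$ and at most $d^k/k!$ choices of $I$. □

**6. Discussion.** We end by comparing the results with earlier work and listing some questions that remain.

(a) *Gaussian noise.* For Gaussian noise of small standard deviation $\sigma$, the expected size of a planar section was bounded in [18]. The bound was improved by Deshpande and Spielman [7], Vershynin [19], Dadush and Huiberts [6], and Huiberts, Lee and Zhang [12]. The last of these bounds has leading term $d^{13/4}\sigma^{-3/2}\log^{7/4}n$. Bach and Huiberts [2] use a partly random plane, and obtain an algorithm with $O(d^{11/4}\sigma^{-1/2}\log^{7/4}n)$ pivots. We do not improve these results for Gaussian noise.

The analyses just cited condition on a basis and study the conditional density of its rows. An upper bound on the original density says little about such conditional densities. Proposition 9 avoids them by summing over all bases before integrating.

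(b) *Other related work.* Borgwardt [4] introduced the polar formulation used in Lemma 4, and analyzed rotationally symmetric distributions. Counting edges by means of a total length or a total angle goes back to Kelner and Spielman [14], and is central in [6], [12] and [2]. In [14], and in the analysis of Bach, Black, Huiberts and Kafer [1], the algorithm itself perturbs the right-hand sides with noise of its own choosing. Freezing all but a few coefficients is standard in the bounded-density model. It is used by Beier and Vöcking [3], Röglin and Teng [17], and Brunsch and Röglin [5] to count Pareto optima of integer programs with random *objectives*. In Corollary 5 the objectives are fixed and the constraints are random.

(c) *Unbounded noise.* Almost surely $N\le(n+1)^d$, and so
$$\mathbf E(N)\le\mathbf E(N;\mathcal E_R)+(n+1)^d\,\mathbf P(\mathcal E_R^c).$$
Suppose that the coordinates satisfy a common exponential tail bound. Then the last term is at most 1 for some $R=O(d^{3/2}\log n)$. Theorem 3(i) thus gives a polynomial bound for all bounded densities with such tails. In particular, it gives another proof that the smoothed complexity under Gaussian noise is polynomial.

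(d) *The exponents.* In contrast with the Gaussian case, a power of $n$ cannot be avoided in Theorem 3. Uniform points in the unit disc are $\phi$-spread with a constant $\phi$, and their convex hull has on average of order $n^{1/3}$ vertices (Rényi and Sulanke [16]). We do not know the best exponents of $n$, $d$ and $\phi$.

(e) *Unperturbed constraints.* Our proof needs every entry of $(A,b)$ to be random. By duality it also covers programs in standard form, $Ax=b$ and $x\ge0$, when $A$ and the objective are random and $b\neq0$ is fixed. It does not cover sparse perturbations, or random inequalities combined with exact sign constraints. The latter case includes matrix games, whose best-reply geometry is studied in [11] and, for stable strategies, goes back to Maynard Smith and Price [15].

(f) *Arbitrary distributions.* In the plane, the convex hull of points with independent, identically and continuously distributed coordinates has $O(\log n)$ vertices on average, whatever the distribution (Devroye [8]; see also [11], Corollary 17). It would be interesting to know whether, for such coordinates in $\mathbb R^d$, the expected size of a planar section is bounded by a polynomial in $n$ and $d$ alone.
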